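\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\pt}{\partial}
\newcommand{\ra}{\rightarrow}
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\par\vspace{.2cm}}
\newcommand{\Pf}{\noindent{\bf Proof:} }
\newcommand{\Rk}{\noindent{\bf Remark} }
\newcommand{\sect}[1]{\section{#1}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defn}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\E}{\mathcal E}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Hm}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
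\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Hitchin-Thorpe Inequality for Einstein $4$-Manifolds with Narrow Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We establish a Hitchin-Thorpe inequality, with a topological boundary term and a volume term, for complete $4$-manifolds of negative Einstein constant with finite second Betti number and finitely many ends, each of bounded width. No model at infinity and no bound on curvature or volume is assumed. We show instead that every end is a cusp asymptotic to $\HH^4$, $\CH^2$ or $\HH^2\times\HH^2$.
\end{abstract}

\sect{Introduction}

The basic obstruction to an Einstein metric on a closed oriented $4$-manifold is the Hitchin-Thorpe inequality $\chi\geq\frac32|\tau|$ between the Euler number and the signature \cite{H}. On a noncompact manifold the index formulas behind it acquire a contribution from infinity. The inequality remains an obstruction only when this contribution can be read off from the topology.

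Dai and Wei \cite{DW} identified the contribution for two kinds of ends, both built on a fibration $F\ra N\stackrel{\pi}{\ra}B$ of the boundary at infinity. These are the fibered cusps $dr^2+\pi^*g_B+e^{-2r}g_F$ and the fibered boundaries $dr^2+r^2\pi^*g_B+g_F$. For an Einstein metric asymptotic to either, with $\dim F>0$, they proved
\be\label{dw}
\chi(M)\geq\tfrac32\left|\tau(M)+\tfrac12\,\mbox{a-}\!\lim\eta\right|,
\ee
where a-$\lim\eta$ is the adiabatic limit of the eta invariant of $N$. The second kind of end forces the metric to be Ricci flat, and that case is now understood without asymptotic assumptions (see below). The first kind forces the Einstein constant to be negative.

In this paper we treat the negative case, and replace the fibration and the model metric by a coarse condition on distances.

\begin{defn}
Let $M$ be a complete connected manifold with finitely many ends, and let $p\in M$. An end $E$ is {\em narrow} if the diameter in $M$ of $E\cap\pt B(p,r)$ stays bounded as $r\ra\infty$.
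\end{defn}

Equivalently, $E$ lies within bounded distance of a geodesic ray. The condition depends only on the bi-Lipschitz class of the metric. Fibered cusps are narrow, and so are the cusps of complex hyperbolic surfaces.

For a closed oriented $3$-manifold $N$ let $\rho(N)=\eta(N)-\eta_{(2)}(N)$ be the Cheeger-Gromov invariant \cite{CG85}. Here $\eta$ is the eta invariant of the signature operator, normalized as in \cite{DW}, and $\eta_{(2)}$ is its $L^2$ analogue on the universal cover of each component. The difference does not depend on the metric.

\begin{theo}\label{main}
Let $(M^4,g)$ be a complete noncompact oriented manifold with $\Ric=-3g$ and $b_2(M)<\infty$. Suppose that $M$ has finitely many ends, all of them narrow. Then $M$ has finite volume, it is the interior of a compact manifold with boundary $N$, and
\[
\chi(M)\ \geq\ \frac32\left|\tau(M)+\frac12\rho(N)\right|+\frac{3}{4\pi^2}\vol(M).
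\]
Equality holds if and only if $W^+\equiv0$ or $W^-\equiv0$.
\end{theo}

\Rk For a fibered cusp $\rho(N)=\mbox{a-}\!\lim\eta$, so the theorem contains the cusp case of (\ref{dw}). Real and complex hyperbolic manifolds of finite volume attain equality. The hypothesis on $b_2$ cannot be omitted: an infinite cyclic cover of a product of two closed hyperbolic surfaces has two narrow ends and infinite volume.

\medskip

The inequality rests on a classification of the ends. We call an end {\em asymptotic} to a symmetric space if, as $x$ tends to infinity in the end, the metrics $\exp_x^*g$ on a ball of fixed radius converge smoothly to the metric of that space.

\begin{theo}\label{ends}
Under the hypotheses of Theorem \ref{main}, each end is diffeomorphic to $N_0\times[0,\infty)$ for a closed aspherical $3$-manifold $N_0$, and one of the following holds.
\begin{enumerate}
\item $N_0$ is Seifert fibered over a hyperbolic $2$-orbifold, and the end is asymptotic to $\HH^2\times\HH^2$.
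\item $N_0$ is a Sol manifold, and the end is asymptotic to $\HH^2\times\HH^2$.
\item $N_0$ is a Nil manifold, and the end is asymptotic to $\CH^2$.
\item $N_0$ is a flat manifold, and the end is asymptotic to $\HH^4$.
\end{enumerate}
The models are scaled so that $\Ric=-3g$.
\end{theo}

All four cases occur. Examples are, in order, the product of a closed and a cusped hyperbolic surface, Hilbert modular surfaces, and complex and real hyperbolic manifolds. For circle bundles the obstruction takes the following form.

\begin{coro}\label{cor}
Let $\Sigma$ be a closed connected oriented surface of self-intersection $e$ in a closed oriented $4$-manifold $X$. If $X\setminus\Sigma$ has a complete Einstein metric with negative constant and narrow end, then $\chi(\Sigma)\leq0$ and
\[ 2\chi(X)-2\chi(\Sigma)>|3\tau(X)-e|. \]
\end{coro}

For instance, remove a smooth curve of degree $d$ from $\mathbb{CP}^2$ and blow up $k\geq(d-3)^2$ points. The result has no such metric. In particular, no complete metric with negative Einstein constant on it is bi-Lipschitz to a fibered cusp at infinity.

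We now compare with earlier work. In the Ricci flat case, Chen and Li \cite{CL} extended (\ref{dw}) under curvature decay and holonomy conditions. Ozuch \cite{O} recently showed that $b_2<\infty$ is equivalent to finiteness of the energy $\int|\Rm|^2$, and obtained a Hitchin-Thorpe inequality with a limiting eta invariant. Li and Zhang \cite{LZ} classified the asymptotic cones under quadratic curvature decay. We add nothing to that case.

In the negative case, Cheeger and Tian \cite{CT} proved that finite energy implies bounded curvature, and studied the resulting collapse. Zerouali \cite{Z} extended (\ref{dw}) to foliated cusps, again with a prescribed model. A result of Y.~Zhang, described in \cite{DW}, assumes an injective $F$-structure and bounded covering geometry. For narrow ends we deduce these properties from the Einstein equation. Lott \cite{L} reports work in progress of Cheeger and Tian on finite volume Einstein ends asymptotic to rays, with real or complex hyperbolic cusps as models. That corresponds to Section 6 below, where the cross-sections shrink to points. Our main new step concerns collapse along circles and $2$-tori, and the proof that the dimension of the collapsed directions stabilizes. Ends of unbounded width, such as those at a normal crossing of two divisors, are not treated here.

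The proof is driven by a monotone quantity on the collapsed limits at infinity. It is modeled on a function that B\"ohm and Lafuente \cite{BL} introduced for Einstein manifolds with a cocompact group action of a single orbit type. Our limits have no such action a priori, and their orbits may be singular. We use a positive harmonic function on the end in place of the Helmholtz decomposition of \cite{BL}, and the maximum principle in place of integration over a compact quotient.

In Section 2 we adapt Ozuch's argument to show that the energy is finite. Section 3 constructs the harmonic function, and Section 4 sets up the limit spaces. These are classified in Sections 5 and 6, and the theorems are proved in Section 7.

\sect{Chopping and the curvature energy}

From now on $(M,g)$ is as in Theorem \ref{main} and $d=\dist(p,\cdot)$. The letters $C,c$ denote positive constants that may depend on $(M,g)$ and may change from line to line.

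Let $\Omega\subset M$ be a compact domain with smooth boundary and second fundamental form $\II$. The Gauss-Bonnet-Chern and Atiyah-Patodi-Singer formulas \cite{APS}, \cite[Section 2]{DW} read
\begin{align}
\chi(\Omega)&=\frac1{8\pi^2}\int_\Omega(|W|^2+6)+\int_{\pt\Omega}Q_1,\label{gb}\\
\tau(\Omega)&=\frac1{12\pi^2}\int_\Omega(|W^+|^2-|W^-|^2)+\int_{\pt\Omega}Q_2-\frac12\eta(\pt\Omega),\label{aps}
\end{align}
where $|Q_1|+|Q_2|\leq C(|\Rm||\II|+|\II|^3)$. Put $\E(r)=\frac1{8\pi^2}\int_{B(p,r)}(|W|^2+6)$.

We use the $\epsilon$-regularity theorem \cite[Theorem 0.8]{CT}. It gives $\epsilon_0,c_0>0$ such that, for $\lambda\leq1$,
\be\label{eps}
\int_{B(x,\lambda)}|\Rm|^2\leq\epsilon_0\quad\Longrightarrow\quad\sup_{B(x,\lambda/2)}|\Rm|\leq c_0\lambda^{-2}.
\ee

\begin{prop}\label{energy}
The function $\E$ is bounded. Consequently $\vol(M)<\infty$, and $\Rm$ and all its covariant derivatives are bounded.
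\end{prop}

The proof is that of Ozuch \cite{O} for Ricci flat manifolds, which builds on \cite{CG91,CT}. We run it at scales at most one, with narrowness replacing volume comparison at large scales. Since the statements in \cite{O} do not cover our situation, we give the details.

Fix $K\geq4$ with $K^2\geq4c_0$. For $0<s\leq1$ define the $1$-Lipschitz function
\[ \ell(x)=\sup\{\lambda\leq s/4K:\ |\Rm|\leq\lambda^{-2}\mbox{ on }B(x,\lambda)\}. \]
By elliptic regularity, $|\nabla^j\Rm|\leq C_j\ell^{-2-j}$. Choose a maximal family of disjoint balls $B(x_i,\ell_i/300)$, where $\ell_i=\ell(x_i)$. The balls $B_i=B(x_i,\ell_i/100)$ cover $M$. By volume comparison they fall into a bounded number of classes, such that the doubles $2B_i$ within a class are disjoint.

Mollifying with the exponential map gives functions $0\leq\phi_i\leq1$, equal to $1$ on $B_i$ and supported in $2B_i$, with $|\nabla^j\phi_i|\leq C_j\ell_i^{-j}$. Let $I_t=\{i:|d(x_i)-t|\leq\ell_i\}$.

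\begin{lem}\label{cut}
For $t\geq1$ we have $\E(t-s/4)\leq b_2(M)+C\,\#I_t$, with $C$ independent of $s$ and $t$.
\end{lem}

\Pf Let $F_0=\sum\pm\phi_i/\sum\phi_i$, with the sign $+$ exactly when $d(x_i)>t$. Then $F_0=-1$ where $d\leq t-s/4$, and $F_0=1$ where $d\geq t+s/4$. Every $B_i$ that meets $\{|F_0|<1\}$ has $i\in I_t$.

Sard's theorem and the Arzel\`a-Ascoli theorem imply the following. Given a bounded subset of $C^6$ of a closed ball in $\R^4$ and $\epsilon>0$, there is $\delta>0$ such that each $\psi$ in the subset satisfies $|\psi+a|+|\nabla\psi|\geq\delta$ for some constant $|a|\leq\epsilon$.

We apply this to one class of balls at a time, after pulling back by $\exp_{x_i}$ and rescaling by $\ell_i$, and add $a_i\phi_i$ to the function. At each step $\epsilon$ is taken small compared with the earlier values of $\delta$. We obtain $F=F_0+\sum a_i\phi_i$ with
\[ |F-F_0|\leq\tfrac12,\qquad |F|+\ell|\nabla F|\geq c,\qquad \ell|\nabla F|+\ell^2|\nabla^2F|\leq C. \]
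Thus $\Omega=\{F\leq0\}$ is a compact smooth domain containing $B(p,t-s/4)$. Its boundary is covered by the $B_i$ with $i\in I_t$, and $|\II|\leq C/\ell$.

For $x\in\pt\Omega$ let $\sigma(x)$ be the volume of the intrinsic ball of radius $\ell(x)/2$ in $\pt\Omega$. On this ball the curvature of $\pt\Omega$ is at most $C\ell(x)^{-2}$ in norm, so $\sigma\leq C\ell^3$. The flow of $\nabla F/|\nabla F|^2$ gives a collar of width $c\ell$ with bounded distortion. Hence
\[ \vol B(x,c\ell(x))\leq C\ell(x)\sigma(x),\qquad \ell_i\vol(\pt\Omega\cap B_i)\leq C\vol(2B_i). \]
By volume comparison $\int_{\pt\Omega\cap B_i}\sigma^{-1}\leq C$. Therefore
\[ \int_{\pt\Omega}|Q_1|\leq C\int_{\pt\Omega}\sigma^{-1}\leq C\,\#I_t. \]

By the Bochner formula and the mean value inequality \cite{Li}, a harmonic $0$-form or $1$-form $\omega$ on $\pt\Omega$ satisfies $|\omega|^2(x)\leq C\sigma(x)^{-1}\|\omega\|_{L^2}^2$. Evaluation at $x$ has rank at most $3$. So an $L^2$-orthonormal basis satisfies $\sum|\omega_j|^2\leq C\sigma^{-1}$, and integration gives $b_0(\pt\Omega)+b_1(\pt\Omega)\leq C\,\#I_t$.

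Finally, Mayer-Vietoris and Poincar\'e duality on $\pt\Omega$ give
\[ \chi(\Omega)\leq b_0(\Omega)+b_2(\Omega)\leq b_0(\pt\Omega)+b_2(M)+b_1(\pt\Omega). \]
The lemma now follows from (\ref{gb}). \qed

\noindent{\bf Proof of Proposition \ref{energy}:} Let $r$ be large and $\Theta=\E(r+s)-\E(r)$. Averaging Lemma \ref{cut} over $t\in[r+s/3,r+2s/3]$ gives
\[ \E(r)\leq b_2(M)+Cs^{-1}\sum\ell_i, \]
where the sum is over the $i$ with $r+s/4\leq d(x_i)\leq r+3s/4$. Let $n_\lambda$ count those with $\lambda/2<\ell_i\leq\lambda$.

By narrowness, these $x_i$ lie in a bounded number of balls of bounded radius. Volume comparison then gives $n_\lambda\leq C\lambda^{-4}$. If $\lambda\leq s/8K$, then (\ref{eps}) and the definition of $\ell$ show that each $B(x_i,K\ell_i)$ has energy more than $\epsilon_0$. These balls have bounded overlap and lie in $\{r\leq d\leq r+s\}$, so $n_\lambda\leq C\Theta$. Summing $\lambda n_\lambda$ over $\lambda=2^{-j}s/4K$, we get $\sum\ell_i\leq C(s^{-3}+\Theta^{3/4})$. Thus
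\be\label{iter}
\E(r)\leq b_2(M)+C(s^{-4}+s^{-1}\Theta^{3/4}).
\ee

Suppose $\E(r)>b_2(M)$. Put $r_j=r+1-2^{-j}$ and $\xi_j=2^{-4j}(\E(r_j)-b_2(M))$. Since $\xi_j\ra0$, some $\xi_j$ is maximal. For this $j$ we have $2^{-4j}(\E(r_{j+1})-\E(r_j))\leq15\xi_j$. Then (\ref{iter}), applied at $r_j$ with $s=2^{-j-1}$, gives $\xi_j\leq C(1+\xi_j^{3/4})$. Hence $\xi_0\leq\xi_j\leq C$, independently of $r$.

So $\E$ is bounded. The curvature bounds follow from (\ref{eps}) and elliptic regularity. \qed

\sect{A harmonic function on a narrow end}

Fix an end, and represent it by a closed connected neighborhood $E$ with smooth compact boundary. Let $\gamma$ be a ray from $p$ that goes out $E$, and put $A(r)=\vol(E\cap\{d\geq r\})$. In this section $r$ and $d(x)$ are large. We write $a\asymp b$ if $c\leq a/b\leq C$.

\begin{lem}\label{decay}
For $s\geq0$ and $x\in E$ we have
\[ A(r+s)\leq Ce^{-cs}A(r),\qquad \vol B(x,1)\asymp A(d(x)). \]
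\end{lem}

\Pf We use the Gauss-Bonnet-Chern formula in the manner of \cite{CT}. Since the curvature is bounded, the chopping theorem of \cite{CG91} applies to $P=E\cap\{r\leq d\leq R\}$. It gives a smooth domain $\Omega$ between $P$ and its $1$-neighborhood $P'$, with $|\II|\leq C$ and
\[ \vol(\pt\Omega)\leq C\vol(P'\setminus P)\leq C\big(A(r-1)-A(r)+A(R)\big). \]
Both terms on the right of (\ref{gb}) tend to $0$ as $r\ra\infty$, uniformly in $R\geq r$. So the integer $\chi(\Omega)$ vanishes, and (\ref{gb}) gives $\vol(P)\leq C\vol(\pt\Omega)$. Letting $R\ra\infty$, we get
\[ A(r)\leq C\big(A(r-1)-A(r)\big), \]
which proves the first claim.

Let $r=d(x)$. By narrowness and volume comparison, $A(r-1)-A(r)\leq C\vol B(x,1)$, and so $A(r)\leq C\vol B(x,1)$. Conversely, $A(r)\geq\vol B(\gamma(r+1),1)\geq c\vol B(x,1)$. \qed

There is a harmonic function $H$ on $E$ that is positive inside and zero on $\pt E$. To construct it, solve Dirichlet problems on an exhaustion, normalize at an interior point, and pass to a limit by the Harnack inequality. By Hopf's lemma we may scale $H$ so that the flux of $\nabla H$ through $\pt E$, toward infinity, equals $1$. Put
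\[ u=\log H,\qquad q=|\nabla u|^2,\qquad\mbox{so that}\quad\Delta u=-q. \]
Away from $\pt E$, all derivatives of $u$ of positive order are bounded, by the Cheng-Yau estimate \cite{Li} and elliptic regularity.

\begin{lem}\label{harm}
We have $H(x)\asymp1/A(d(x))$. In particular $u$ is proper near infinity, and for $x,x'\in E$ with $d(x)\leq d(x')$,
\be\label{qi}
u(x')-u(x)\geq c\dist(x,x')-C.
\ee
\end{lem}

\Pf Let $r=d(x)$. By narrowness and the gradient bound, $H\asymp H(x)$ on $E\cap\{r\leq d\leq r+1\}$. Let $\phi$ be a function of $d$ that rises linearly from $0$ to $1$ across this shell. Then
\[ 1=\int_E\langle\nabla\phi,\nabla H\rangle\leq CH(x)A(r). \]
This is the lower bound, and it shows that $H$ is proper.

The coarea formula now gives $\int_{\{H\leq t\}}|\nabla H|^2=t$. Since $\Delta|\nabla H|^2\geq-6|\nabla H|^2$, the mean value inequality yields
\[ |\nabla H|^2(x)\leq\frac{C}{\vol B(x,1)}\int_{B(x,1)}|\nabla H|^2\leq\frac{CH(x)}{A(d(x))}. \]
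That is, $|\nabla\sqrt H|\leq CA(d)^{-1/2}$. Integrating along $\gamma$ and using the exponential decay of $A$, we get $\sqrt{H(\gamma(r))}\leq CA(r)^{-1/2}$. This is the upper bound.

Finally, (\ref{qi}) follows from Lemma \ref{decay}, since $\dist(x,x')\leq d(x')-d(x)+C$. \qed

\sect{Collapsed geometry at infinity}

We first recall what we need from the theory of collapse with bounded curvature. Parts (i), (ii) and (iii) below come respectively from \cite{F88}, \cite{F87} and \cite{F89,CFG}. We write $\Hm^m$ for Hausdorff measure.

\begin{prop}\label{fuk}
Let $(M_i^n,x_i)$ be complete manifolds with uniform bounds on $\Rm$ and on each of its covariant derivatives. Suppose they converge to a space $Y$ of dimension $n-k$, and that constant multiples of their volume measures converge to a nonzero Radon measure $\nu$. Then there is $r_0>0$, depending only on the bounds, with the following properties.
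\begin{enumerate}
\item[(i)] If $z_i\ra z\in Y$, then a subsequence of the metrics $\exp_{z_i}^*g_i$ on balls of radius $r_0$ converges smoothly to a metric on a ball $\tilde B$. The ball $B(z,r_0/2)$ is the quotient of the corresponding ball in $\tilde B$ by a local Lie group of isometries. Its Lie algebra $\fg$ is a $k$-dimensional nilpotent algebra of Killing fields. Overlapping charts are related by local isometries that preserve $\fg$.
\item[(ii)] We have $\nu=v\,\Hm^{n-k}$, where $v$ is continuous and lifts to $|X_1\wedge\dots\wedge X_k|$ for a suitable basis of $\fg$. The set $\{v>0\}$ is a connected, dense Riemannian orbifold.
\item[(iii)] Suppose that the diameters are bounded and $v>0$ everywhere. Then, for large $i$, $M_i$ fibers over $Y$ in the orbifold sense, with infranil fibers. The Lie algebras of the fibers converge to $\fg$, compatibly with holonomy. The preimage of a small ball has a universal cover whose injectivity radius, over the concentric half ball, is bounded below independently of $i$.
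\end{enumerate}
\end{prop}

By (\ref{qi}) we can fix $b$ such that $u(\gamma(r+b))\geq u(\gamma(r))+1$ for large $r$. Put $x_j=\gamma(jb)$. Every point of $E$ is within bounded distance of some $x_j$.

Consider the data $(M,x_j,H(x_j)\vol,u-u(x_j),q)$, where $u$ and $q$ are extended from the far part of $E$ to Lipschitz functions on $M$. We use pointed measured Gromov-Hausdorff convergence, together with locally uniform convergence of the two functions. By Section 3 the sequence has compact closure in this metrizable topology. Let $\Y$ be its compact set of limit points. We write these as $(Y,y,\nu,u,q)$, or simply as $Y$.

Each $Y\in\Y$ is an Alexandrov space with curvature at least $-C$. It contains a line, and it is collapsed because $\vol B(x_j,1)\ra0$. So $\dim Y=4-k$ with $k\in\{1,2,3\}$. We call $k$ the {\em rank} of $Y$. The function $u:Y\ra\R$ is onto, and
\be\label{lim1}
|u(z)-u(z')|\geq c\dist(z,z')-C,\qquad e^{u(z)}\nu(B(z,1))\asymp1.
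\ee
Since $H$ has flux $1$, the coarea formula gives, in the limit,
\be\label{flux}
\int_Y\psi(u)\,q\,e^u\,d\nu=\int_\R\psi\qquad\mbox{for }\psi\in C_c(\R).
\ee

On each chart $\tilde B$ we have $\Ric=-3g$. The lift of $u$ is smooth and $\fg$-invariant, and $\Delta u=-|\nabla u|^2=-q$. Differential operators will always be computed on $\tilde B$. The metric, $u$ and the Killing fields are real analytic there \cite{B}.

If $Y$ is the limit along $x_{j_i}$, we call any subsequential limit $Y^+$ along $x_{j_i+1}$ a {\em successor} of $Y$. It is the same space with a new base point $y^+$, where $u(y^+)\geq1$. Its data are $u-u(y^+)$ and $e^{u(y^+)}\nu$. In particular $ve^u$ is unchanged.

The next lemma is a standard fact about Lyapunov functions on limit sets.

\begin{lem}\label{trap}
Let $\mu:\Y\ra[-\infty,\infty]$ be continuous, with $\mu(Y^+)\geq\mu(Y)$ for every $Y$ and every successor $Y^+$. Suppose that equality occurs only when $\mu(Y)$ lies in a fixed countable set. Then $\mu$ is constant.
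\end{lem}

\Pf Extend $\mu$ continuously to the closure of the sequence, and let $\mu_j$ be its value on the $j$th term. The limit points of $(\mu_j)$ form the set $\mu(\Y)$.

If $\mu$ is not constant, choose $a$ strictly between its extreme values and outside the countable set. Then $\mu_j\geq a>\mu_{j+1}$ for infinitely many $j$. In the limit $\mu(Y)\geq a\geq\mu(Y^+)$ for some $Y$ and $Y^+$. So $\mu(Y)=\mu(Y^+)=a$, a contradiction. \qed

\sect{Collapse along circles and tori}

In this section $Y\in\Y$ has rank $k\leq2$, so $\fg$ is abelian. On $\{v>0\}$ let $\Pi$ be the orthogonal projection onto the orbits of $\fg$. Define
\[ f=\tfrac12q+3(u+\log v),\qquad \Delta_u=\Delta+2\langle\nabla u,\nabla\,\cdot\,\rangle. \]
We set $f=-\infty$ where $v=0$, so that $e^{f/3}$ is continuous on $Y$. The following identity is the counterpart of the key differential inequality of \cite{BL}.

\begin{lem}\label{ident}
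On $\{v>0\}$ we have $\Delta_ue^{-u}=0$ and
\be\label{key}
\Delta_uf=|\nabla^2u+3\Pi|^2+3T.
\ee
Here $T\geq0$, and $T\equiv0$ only if the distribution orthogonal to the orbits is integrable.
\end{lem}

\Pf From $\Delta u=-q$ and the Bochner formula,
\be\label{boch}
\Delta_ue^{-u}=0,\qquad\Delta_uu=q,\qquad\tfrac12\Delta_uq=|\nabla^2u|^2-3q.
\ee

Let $X_a$ be a basis of $\fg$ that is orthonormal at the point considered, and let $h_{ab}=\langle X_a,X_b\rangle$. Then $v$ is a constant multiple of $\sqrt{\det h}$. The $X_a$ are commuting Killing fields with $\Delta X_a=3X_a$. Hence
\[ \nabla h_{ab}=-2\nabla_{X_a}X_b,\qquad\Delta h_{ab}=2\langle\nabla X_a,\nabla X_b\rangle+6h_{ab}, \]
and $\nabla h_{ab}$ is orthogonal to the orbits. It follows that
\[ \Delta\log v=3k+\sum_a|\nabla X_a|^2-2\sum_{a,b}|\nabla_{X_a}X_b|^2=3k+T, \]
where $T$ is the sum of the squared norms of the purely horizontal blocks of the skew tensors $\nabla X_a$. By the Frobenius theorem, these blocks vanish exactly when the horizontal distribution is integrable.

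Since $u$ is invariant,
\be\label{vert}
\nabla^2u(X_a,X_b)=\tfrac12\langle\nabla h_{ab},\nabla u\rangle.
\ee
Taking the trace gives $\langle\nabla\log v,\nabla u\rangle=\langle\nabla^2u,\Pi\rangle$. So
\[ \Delta_u\log v=3k+T+2\langle\nabla^2u,\Pi\rangle. \]
Together with (\ref{boch}) and $|\Pi|^2=k$, this proves (\ref{key}). \qed

\begin{lem}\label{lip}
Let $r_1=r_0/20$. For $z\in Y$, the function $v$ is Lipschitz on $B(z,2r_1)$ with constant $C\sup_{B(z,r_1)}v$. Consequently
\[ v(z)\leq Ce^{C\dist(y,z)}\sup_{B(y,r_1)}v. \]
The constants are uniform over the spaces in $\Y$ of rank at most $2$.
\end{lem}

\Pf Choose a basis $X_a$ of $\fg$ whose $1$-jets at the center of $\tilde B$ are orthonormal. By the equation $\nabla^2X=\Rm*X$, the $X_a$ are bounded in $C^2$. It suffices to bound $\sup|X_1\wedge\dots\wedge X_k|$ from below on the ball of radius $r_1$.

If there were no such bound, a limit would give $k$ independent Killing fields whose wedge product vanishes on an open set. This is impossible for $k=1$. For $k=2$ we would have $X_2=\phi X_1$ on an open set where $X_1\neq0$. The Killing equation then forces $d\phi=0$, a contradiction.

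The second claim follows by iterating the first. \qed

Let $m(t)$ be the maximum of $f$ on the compact set $\{u=t\}$. We call $Y$ {\em rigid} if $f$ is constant.

\begin{lem}\label{mono}
The function $m$ is finite, nondecreasing and left continuous. It is strictly increasing unless $Y$ is rigid.
\end{lem}

\Pf For $\epsilon\geq0$ let $f_\epsilon=f-\epsilon e^{-u}$. On the connected set $\{v>0\}$ it is analytic and satisfies $\Delta_uf_\epsilon\geq0$. By the strong maximum principle and analytic continuation, it is constant there if it has a local maximum.

By Lemma \ref{lip} and (\ref{lim1}) we have $f\leq C+C|u|$. So for $\epsilon>0$, $f_\epsilon\ra-\infty$ as $u\ra-\infty$. Hence $f_\epsilon$ has a finite maximum on $\{u\leq t\}$, and this is attained where $u=t$. Letting $\epsilon\ra0$ gives $f\leq m(t)$ on $\{u\leq t\}$. Thus $m$ is finite and nondecreasing.

If $m(t')=m(t)$ for some $t'<t$, then $f$ has a local maximum. So $f$ is constant on $\{v>0\}$, and by continuity of $e^{f/3}$ it is constant on $Y$.

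Finally, $e^u$ is harmonic and nonconstant, so every point of $\{u=t\}$ is a limit of points where $u<t$. This gives left continuity. \qed

\begin{lem}\label{rigid}
If $Y$ is rigid, then $q=3k$ and the charts $\tilde B$ are locally isometric to $\HH^2\times\HH^2$. Moreover $Y=Z\times\R$. Here $Z$ is a closed hyperbolic $2$-orbifold if $k=1$, and a circle or an interval if $k=2$. The value of $f$ lies in a countable set that is independent of $Y$.
\end{lem}

\Pf Since $f$ is finite everywhere, $v>0$ and $Y$ is an orbifold. By (\ref{key}), $T=0$ and $\nabla^2u=-3\Pi$. Taking the trace gives $q=3k$, and so $ve^u$ is constant.

The function $r=u/\sqrt{3k}$ has parallel unit gradient on $Y$. Thus $Y=Z\times\R$, and $Z$ is compact by (\ref{lim1}). The horizontal distribution is integrable, so (\ref{vert}) shows that locally on $\tilde B$
\[ g=dr^2+g_Z+e^{-2u/k}\sum\Phi_{ab}\,d\xi_a\,d\xi_b. \]
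Here $X_a=\pt/\pt\xi_a$, the matrix $\Phi$ depends only on the point of $Z$, and $\det\Phi$ is constant. From (\ref{flux}) we get $ve^u=(\sqrt{3k}\,|Z|)^{-1}$, where $|Z|$ is the volume of $Z$. So $|Z|$ determines $f$, and it remains to show that $|Z|$ takes only countably many values.

If $k=1$, then $g$ is the product of $g_Z$ with $dr^2+e^{-2\sqrt3r}d\xi^2$. The Einstein equation says that $Z$ has curvature $-3$. By the orbifold Gauss-Bonnet formula, $|Z|\in\pi\mathbb Q$.

If $k=2$, let $s$ be arc length on $Z$, and let $J=\frac12\Phi^{-1}\pt_s\Phi$, which is traceless. The Einstein equation along the orbits is $\operatorname{div}(vh^{-1}\nabla h)=6v\,\mathrm{Id}$, with the divergence taken on $Y$. It reduces to $\pt_sJ=0$. The equation $\Ric(\pt_s,\pt_s)=-3$ reads $\tr J^2=3$. After a change of basis in $\fg$,
\[ g=dr^2+ds^2+e^{-\sqrt6(r-s)}d\xi_1^2+e^{-\sqrt6(r+s)}d\xi_2^2. \]
This is $\HH^2\times\HH^2$ in the coordinates $(r\mp s)/\sqrt2$.

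Let $l=|Z|$ if $Z$ is a circle, and $l=2|Z|$ if $Z$ is an interval. The holonomy $P$ of $\fg$ around the closed orbifold geodesic of length $l$ carries $\Phi(s)$ to $\Phi(s+l)$ for all $s$. So $P$ commutes with $J$, and $\tr P^2=2\cosh(\sqrt6\,l)$.

Now let $Y$ be the limit along $x_{j_i}$. Since $q=6$ on $Y$, the level sets of $u$ through the points $x_{j_i}$ are smooth for large $i$. They have uniform bounds on curvature and its derivatives, and they converge to $Z$. By Proposition \ref{fuk}(iii) they fiber over $Z$ with flat $2$-dimensional fibers, and their holonomies converge to $P$. These holonomies preserve the translation lattices of the fibers. Hence $2\cosh(\sqrt6\,l)$ is an integer. \qed

\begin{prop}\label{low}
Let $k$ be the least rank that occurs in $\Y$. If $k\leq2$, then every $Y\in\Y$ has rank $k$ and is rigid.
\end{prop}

\Pf Put $\mu(Y)=m(0)$ if $Y$ has rank $k$, and $\mu(Y)=+\infty$ otherwise. For $Y$ of rank $k$ we have $\mu(Y^+)=m(u(y^+))$. By Lemmas \ref{mono} and \ref{rigid}, $\mu$ satisfies the monotonicity hypothesis of Lemma \ref{trap}.

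We check that $\mu$ is continuous. Let $Y_i\ra Y$ in $\Y$. If all $Y_i$ have rank greater than $k$, then so does $Y$. So we may assume that all $Y_i$ have rank $k$. The measures $\Hm^{4-k}$ on $Y_i$ then converge weakly to $\Hm^{4-k}$ on $Y$ \cite[Theorem 10.8]{BGP}.

Suppose that $Y$ has rank greater than $k$. Then the limit of these measures is zero. Apply (\ref{flux}) on $Y_i$, with a fixed $\psi\geq0$ supported in $[-2,-1]$. Since $q$ is bounded, the supremum of $v_ie^{u_i}$ on $\{-2\leq u_i\leq-1\}$ tends to infinity. By Lemma \ref{mono}, $\mu(Y_i)\ra\infty=\mu(Y)$.

Suppose that $Y$ has rank $k$, and let $\lambda_i=\sup_{B(y_i,r_1)}v_i$. By Lemma \ref{lip}, a subsequence of $v_i/\lambda_i$ converges locally uniformly to a nonzero continuous function. Since $v_i\Hm^{4-k}\ra v\Hm^{4-k}$, the $\lambda_i$ converge to a positive number, and $v_i\ra v$ locally uniformly. So $e^{f_i/3}\ra e^{f/3}$ locally uniformly. This gives $\limsup\mu(Y_i)\leq m(0)$, and $\liminf\mu(Y_i)\geq m(-\delta)$ for every $\delta>0$. By left continuity, $\mu(Y_i)\ra\mu(Y)$.

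By Lemma \ref{trap}, $\mu$ is constant, and the constant is finite. So every $Y$ has rank $k$ and satisfies $m(0)=m(u(y^+))$. By Lemma \ref{mono} it is rigid. \qed

\sect{Collapse to a line}

\begin{prop}\label{three}
Suppose that every $Y\in\Y$ has rank $3$. Then one of the following holds for all $Y\in\Y$ simultaneously.
\begin{enumerate}
\item $\fg$ is abelian, the charts are locally $\HH^4$, and $q=9$.
\item $\fg$ is the Heisenberg algebra, the charts are locally $\CH^2$, and $q=8$.
\end{enumerate}
\end{prop}

\Pf Here $Y=\R$. Let $r$ be arc length, with $r(y)=0$ and $u\ra\infty$ as $r\ra\infty$. As $Y$ has no boundary, all orbits are hypersurfaces. So the charts patch to a metric $dr^2+g_r$, $r\in\R$, where the $g_r$ are left invariant metrics on the group of $\fg$.

The Ricci endomorphism $\Ric_r$ of $g_r$ has eigenvalues $(-n,-n,n)$. If $\fg$ is abelian, then $n=0$. Otherwise $n=\kappa^2/2>0$, where $[e_1,e_2]=\kappa e_3$ in an orthonormal basis with $e_3$ central.

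Let $S=-\frac12g_r^{-1}g_r'$ and $\theta=\tr S=-v'/v$. Since $S$ solves the Riccati equation on all of $\R$, it is uniformly bounded, together with its covariant derivatives along $\pt_r$. By the Gauss equation $n$ is bounded. By (\ref{lim1}), $v\asymp e^{-u}$, which decays exponentially as $r\ra\infty$.

The tangential Einstein equation is
\be\label{ode}
(vS)'=-v(3+\Ric_r).
\ee
Its trace is $v''=(9-n)v$. Convergence in $\Y$ gives smooth convergence of $v$, so $\mu(Y)=n(0)$ is continuous on $\Y$.

Suppose $n>0$. The Codazzi equation gives $\tr(S\circ\operatorname{ad}_X)=0$ for all $X\in\fg$, which means that $Se_3=S_3e_3$ for a scalar $S_3$. So the orthogonal complement of the center does not depend on $r$. Moreover $w=(\log n)'=2(\theta-2S_3)$ is bounded. From (\ref{ode}),
\[ (vw)'=-6v(1-n),\qquad\mbox{that is,}\qquad w'=\theta w-6(1-n). \]
Since $\log n$ is bounded above, there are points along which $n\ra\sup n$, $w\ra0$ and $\limsup w'\leq0$. Hence $n\leq1$. Integrating from infinity,
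\[ w(r)=\frac6{v(r)}\int_r^\infty v(1-n)\ \geq0. \]
If $w$ vanishes somewhere, then $n=1$ on a half line, and so $n\equiv1$ by analyticity.

Thus $\mu(Y^+)\geq\mu(Y)$ in all cases, with equality only if $n\equiv0$ or $n\equiv1$. By Lemma \ref{trap}, either $n\equiv0$ for all $Y$, or $n\equiv1$ for all $Y$.

In either case $D=3+\Ric_r$ does not depend on $r$, and (\ref{ode}) gives $S=Dv^{-1}\int_r^\infty v$. Therefore $\theta>0$ and $\theta'=\theta^2-\tr D$. The only positive solution on $\R$ is $\theta=\sqrt{\tr D}$. For $n=0$ we get $S=\mathrm{Id}$, which is $\HH^4$. For $n=1$ we get $S=\diag(1,1,2)/\sqrt2$ and $\kappa=\sqrt2$, which is $\CH^2$ in horospherical coordinates.

Finally, $e^u$ is harmonic and tends to $0$ as $r\ra-\infty$. So $u=\theta r$ and $q=\tr D$. \qed

\sect{Proof of the theorems}

\noindent{\bf Proof of Theorem \ref{ends}:} By Propositions \ref{low} and \ref{three}, all $Y\in\Y$ have the same rank $k$, the same local model, and the same constant value $q\geq3$. Every point of $E$ is within bounded distance of some $x_j$. So $E$ is asymptotic to that model, and $|\nabla u|\geq1$ near infinity.

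As $u$ is proper, for large $t_0$ the set $\{u\geq t_0\}$ is diffeomorphic to $N_0\times[t_0,\infty)$, with $N_0$ closed and connected. The level sets $N_t=\{u=t\}$ have bounded diameter. Their second fundamental forms and curvatures are bounded, with all derivatives. Since $\int_{N_t}|\nabla u|e^t=1$, we have $\vol(N_t)\leq e^{-t}$.

Any sequence $t_i\ra\infty$ has a subsequence along which $N_{t_i}$ converges to a level set $Z$ of $u$ in some $Y\in\Y$. By Proposition \ref{fuk}(iii), $N_{t_i}$ fibers over $Z$.

If $k=1$, this is a Seifert fibration over a hyperbolic orbifold. If $k=2$, then $\tr P^2>2$ in the proof of Lemma \ref{rigid}. So $N_0$ is finitely covered by a torus bundle with hyperbolic monodromy, and it is a Sol manifold \cite{S}. If $k=3$, then $N_0$ is infranil. In the $\CH^2$ case its Lie algebra is not abelian, so it is a Nil manifold.

In the $\HH^4$ case, identify the $N_t$ by the flow of $\nabla u/|\nabla u|^2$. Their metrics then satisfy $\pt_tg_t=(-\frac23+o(1))g_t$. Fix $\epsilon>0$ and work on the universal cover of $N_0$. For large $t$, a $g_{t_0}$-ball of radius $e^{(1/3-\epsilon)t}$ lies in a unit ball of $g_t$. Its $g_{t_0}$-volume is therefore at most $Ce^{(1+\epsilon)t}$. So $\pi_1(N_0)$ has growth of degree less than $4$. This excludes Nil, and $N_0$ is flat. \qed

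\begin{lem}\label{eta}
For each end, $\eta(N_t)\ra\rho(N_0)$ as $t\ra\infty$.
\end{lem}

\Pf Let $N_{t_i}\ra Z$ as above. The orbifold $Z$ is a quotient of a contractible manifold $\tilde Z$, namely $\HH^2$, $\R$ or a point. The pullback of the fibration to $\tilde Z$ is a trivial bundle that covers $N_{t_i}$. So the preimage in $N_{t_i}$ of a small ball of $Z$ is $\pi_1$-injective.

By Proposition \ref{fuk}(iii), the universal covers of the $N_{t_i}$ have injectivity radius bounded below. Since the sequence $t_i$ was arbitrary, this holds uniformly for large $t$. For manifolds whose universal covers have uniformly bounded geometry, Cheeger and Gromov \cite{CG85} proved that $|\eta_{(2)}|\leq C\vol$. Hence
\[ |\eta(N_t)-\rho(N_0)|=|\eta_{(2)}(N_t)|\leq Ce^{-t}. \]
\qed

\noindent{\bf Proof of Theorem \ref{main}:} The volume is finite by Proposition \ref{energy}. Let $M_t$ be obtained from $M$ by removing $\{u>t\}$ from every end. For large $t$ it is a compact manifold with boundary $N$, and its interior is diffeomorphic to $M$.

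Apply (\ref{gb}) and (\ref{aps}) to $M_t$. The forms $Q_1,Q_2$ are bounded and $\vol(\pt M_t)\ra0$. By Lemma \ref{eta},
\[ \chi(M)=\frac1{8\pi^2}\int_M(|W|^2+6),\qquad\tau(M)+\frac12\rho(N)=\frac1{12\pi^2}\int_M(|W^+|^2-|W^-|^2). \]
Therefore
\[ \chi(M)\pm\frac32\Big(\tau(M)+\frac12\rho(N)\Big)=\frac3{4\pi^2}\vol(M)+\frac1{4\pi^2}\int_M|W^\pm|^2. \]
This gives the inequality and its equality case. \qed

For a fibered cusp, comparison with the signature formula of \cite{DW} gives $\rho(N)=\mbox{a-}\!\lim\eta$, as stated in the introduction.

Note also that $\rho(N)$ depends only on the oriented manifold $M$. Indeed, the boundary of any other compactification of $M$ as a manifold with boundary is homotopy equivalent to $N$, preserving orientation. Closed aspherical $3$-manifolds are topologically rigid \cite{KL}, so that boundary is diffeomorphic to $N$, again preserving orientation.

\medskip

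\noindent{\bf Proof of Corollary \ref{cor}:} Here $M=X\setminus\Sigma$, and $N$ is the normal circle bundle of $\Sigma$. It is aspherical by Theorem \ref{ends}, so $\chi(\Sigma)\leq0$.

Shrinking the fibers of $N$ then keeps the geometry of the universal cover bounded. So $\rho(N)$ is the adiabatic limit of the eta invariant. With $N$ oriented as the boundary of the normal disc bundle, half of this limit is $e/3-\sign e$; see \cite{DZ} and \cite[Section 5]{DW}. As the boundary of $M$, $N$ has the opposite orientation.

By Novikov additivity, $\tau(M)=\tau(X)-\sign e$. Thus $\tau(M)+\frac12\rho(N)=\tau(X)-e/3$. Also $\chi(M)=\chi(X)-\chi(\Sigma)$. Theorem \ref{main} and $\vol(M)>0$ now give the strict inequality. \qed

\end{document}
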